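# Bulk correlation functions of conformal loop ensembles and minimal models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We assign heights to the nested loops of a conformal loop ensemble and compute their correlation functions at any number of interior points. When the heights walk on an ADE Dynkin diagram, these are the correlation functions of the order fields of the corresponding unitary minimal model. Every unitary minimal model arises in this way, including the three-state Potts model. For alternating signs and $8/3<\kappa<4$, the correlation functions are explicit Coulomb gas integrals. At $\kappa=8/3$ the same integrals extend Schramm's left-passage formula to any number of points.

## 1. Introduction

Critical planar models have two continuum descriptions. One uses local fields, whose correlation functions solve the differential equations of Belavin, Polyakov and Zamolodchikov [BPZ]. The other uses random curves: the Schramm–Loewner evolution (SLE) and the conformal loop ensemble (CLE).

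For boundary fields the link between them is well understood. Kytölä and Peltola [KP] gave a quantum group method for constructing the boundary correlation functions that SLE requires. They also point to single-valued bulk correlation functions and to weights outside the first row of the Kac table. In this article we prove that such bulk functions are expectations in the loop ensemble.

The difficulty is that no curve starts at a bulk point, so Itô's formula gives no differential equation there. We argue in the opposite direction. A correlation function of the field theory, with two boundary fields inserted, is a martingale along an exploration of the loops. When the exploration has separated all the bulk points, only one-point functions remain.

### 1.1. Correlation functions from nested loops

Let $\kappa\in(8/3,8)\setminus\{4\}$, and put $\nu=4/\kappa$ and $\mathsf n=-2\cos\pi\nu$. Consider nested $\mathrm{CLE}_\kappa$ in a simply connected domain $D\neq\mathbb C$. We write $r_D(z)$ for the conformal radius.

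Let $p$ be a stochastic matrix on a finite set of *heights*. The boundary has a given height $a$. If a loop's parent has height $b$, the loop receives height $b'$ with probability $p(b,b')$, independently for different loops. Let $H_\epsilon(z)$ be the height of the innermost loop around $z$ whose conformal radius seen from $z$ is at least $\epsilon$. If there is no such loop, it is the boundary height.

A *field* is an eigenfunction $\varphi$ of $p$ with eigenvalue $2\cos(\pi\theta)/\mathsf n$, where $|1-\nu|<\theta<\min(1,\nu)$. Its dimension and normalizing constant are

$$\Delta=\frac{\theta^2-(1-\nu)^2}{2\nu}\in\Big(0,1-\frac\kappa8\Big),\qquad c_\theta=\frac{\theta\,(\mathsf n-2\cos\pi\theta)}{2\pi\nu\Delta\sin\pi\theta}. \tag{1.1}$$

For fields $\varphi_1,\dots,\varphi_N$ and distinct points $\boldsymbol z=(z_1,\dots,z_N)$, we study

$$\big\langle\varphi_1(z_1)\cdots\varphi_N(z_N)\big\rangle_D^a=\lim_{\epsilon\to0}\mathsf E\prod_{j=1}^N\frac{\varphi_j(H_\epsilon(z_j))}{c_{\theta_j}\,\epsilon^{\Delta_j}} . \tag{1.2}$$

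The existence of this limit is part of our result.

There is also a version $\langle\cdots\rangle^{ab}_{D,I}$ with two boundary heights, where $p(a,b)>0$. Here $I$ is a boundary arc running counterclockwise from $y$ to $x$. Sample a chordal $\mathrm{SLE}_\kappa$ from $x$ to $y$, and independent nested CLEs in the components of its complement. Components on the side of $I$ get boundary height $b$, and the others get $a$.

### 1.2. The role of the quantum group

Let $\Gamma$ be an ADE Dynkin diagram with Coxeter number $\mathsf h$ and Perron–Frobenius vector $S$. Choose $\mathsf h'=\mathsf h\pm1$ with $\mathsf h,\mathsf h'\ge3$, and set

$$\kappa=\frac{4\mathsf h}{\mathsf h'},\qquad p(a,b)=\frac{S_b}{\mathsf n\,S_a}\,\mathbf 1_{a\sim b}. \tag{1.3}$$

Then $\mathsf n=2\cos(\pi/\mathsf h)$. The fields have $\theta=m/\mathsf h$, where $m$ is an exponent of $\Gamma$ with $2\le m<\min(\mathsf h,\mathsf h')$. Their dimensions are $\Delta=2h_{m,m}$, with

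$$h_{r,s}=\frac{(s\nu-r)^2-(\nu-1)^2}{4\nu}.$$

The pair $(A_{\mathsf h'-1},\Gamma)$ labels a unitary minimal model of central charge $1-6/(\mathsf h\mathsf h')$, and these pairs exhaust the classification [CIZ].

The quantum group enters through its category of intertwiners, the Temperley–Lieb category. This category describes the first row of the Kac table, and it also acts on paths in $\Gamma$. One of its relations says that a pair of boundary fields $a\to b\to a$, averaged over $b$ with the weights (1.3), fuses into the vacuum module alone. This is the condition that preserves the martingale property when the exploration begins a new loop.

### 1.3. The main result

For $\kappa\in[8/3,4)$, $x\in\mathbb R$ and distinct $z_j$ in the upper half-plane $\mathbb H$, define

$$\mathcal I_\kappa(x;\boldsymbol z)=\prod_j\frac{(2\operatorname{Im}z_j)^{\kappa/8}}{|z_j-x|}\prod_{j<k}\big|(z_j-z_k)(z_j-\bar z_k)\big|^{\kappa/4}\int\prod_{r<s}(w_r-w_s)^{\kappa/2}\prod_{r=1}^N\frac{(w_r-x)\,\mathrm dw_r}{\mathrm iB\,Q(w_r)^{\kappa/4}} . \tag{1.4}$$

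Here $Q(w)=\prod_j(w-z_j)(w-\bar z_j)$, and $B$ is the value of Euler's beta function at $(1-\frac\kappa4,1-\frac\kappa4)$. The variable $w_r$ runs from $\bar z_r$ to $z_r$. The contours are disjoint simple arcs, each symmetric under conjugation. All fractional powers are positive when all the $w_r$ are real. We put $\mathcal I_\kappa(\boldsymbol z)=\mathcal I_\kappa(-\infty;\boldsymbol z)$, which amounts to deleting the factors that contain $x$.

**Theorem** (Theorems 5.4 and 5.5). *The following hold for every $N$.*

* **(ADE)** *For the heights (1.3), the limits (1.2) exist and equal the bulk correlation functions of the minimal model $(A_{\mathsf h'-1},\Gamma)$. In particular, they satisfy all its BPZ equations at every $z_j$ and $\bar z_j$.*
* **(SPIN)** *Let $8/3<\kappa<4$, and let the height be a sign $\sigma$ that flips across each loop. Then*
$$\langle\sigma(z_1)\cdots\sigma(z_N)\rangle^+_{\mathbb H}=\mathcal I_\kappa(\boldsymbol z),\qquad \langle\sigma(z_1)\cdots\sigma(z_N)\rangle^{+-}_{\mathbb H,(-\infty,x]}=\mathcal I_\kappa(x;\boldsymbol z).$$

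We add some comments on related work.

* Height models on Dynkin diagrams are due to Pasquier [Pas], with dilute versions in [WNS]. Their relation to SLE was proposed by Cardy [Car]. Part (ADE) proves the continuum form of these predictions.
* Gamsa and Cardy [GC] predicted that the sign field, which they call a twist operator, is degenerate at level two. Part (SPIN) proves this.
* At $\kappa=3$ and $16/3$, the correlations of any number of Ising spins are known from the lattice [CHI]. At $\kappa=4$, Dubédat [Dub] identified loop observables with tau functions by a martingale argument. Both works use free-field structure. The general use of correlation functions as SLE martingales goes back to Bauer and Bernard [BB].
* For general $\kappa$, three-point functions were computed in [ACSW, A+]. Recent conformal block expansions of loop correlation functions appear in [DJNS, JSW, CJSW]. To our knowledge, BPZ equations at arbitrarily many bulk points had not been derived from CLE outside the free-field cases.
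* The function $\mathcal I_\kappa(\boldsymbol z)$ is an analytic continuation of a boundary Coulomb gas integral of the kind studied in [KP, FLPW], at the *dual* parameter $16/\kappa$. The function (1.4) combines the weights $h_{1,2}$ and $h_{2,1}$.

### 1.4. Two example applications

**1.4.1. Application to the three-state Potts model.** Take $\Gamma=D_4$ and $\mathsf h'=5$, so that $\kappa=24/5$. The heights alternate between the central vertex and a uniformly chosen leaf. This is the Edwards–Sokal coloring of the continuum clusters with three colors.

Let $\sigma$ equal the three cube roots of unity on the leaves and $0$ at the center. It is a field with $m=3$ and $\Delta=2/15$. By (ADE), all correlations of $\sigma$ and $\bar\sigma$, with fixed or free boundary conditions, are those of the Potts conformal field theory with $c=4/5$. They satisfy its BPZ equations of orders six and nine.

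**1.4.2. Application to left-passage probabilities.** Consider $\mathrm{SLE}_{8/3}$ from $0$ to $\infty$. Let $\sigma_j=1$ if $z_j$ lies to the right of the curve, and $\sigma_j=-1$ otherwise. Theorem 5.5 gives, for any signs $e_j$,

$$\mathsf P[\sigma_1=e_1,\dots,\sigma_N=e_N]=2^{-N}\sum_{J\subset\{1,\dots,N\}}\mathcal I_{8/3}(0;\boldsymbol z_J)\prod_{j\in J}e_j . \tag{1.5}$$

The case $N=1$ is Schramm's formula [Sch]. The case $N=2$ was predicted by Simmons and Cardy [SC] and proved by Beliaev and Johansson Viklund [BV].

### 1.5. Organization of this article

Section 2 lists the properties required of a candidate correlation function and proves the estimates on CLE. Section 3 verifies these properties for the integrals (1.4), and Section 4 for the minimal models. Section 5 gives the martingale argument and ends with the main theorems. One contour argument is deferred to Appendix A.

## 2. The loop ensemble

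### 2.1. Admissible families of functions

Fix fields $\varphi_1,\dots,\varphi_N$. Suppose that functions $F^a_D(\boldsymbol z_J)$ and $F^{ab}_{D,I}(\boldsymbol z_J)$ are given for all $J\subset\{1,\dots,N\}$, and that they equal $1$ for $J=\emptyset$. We allow degenerate arcs: $F^{ab}_{D,I}$ means $F_D^a$ if $I$ is a point, and $F^b_D$ if $I$ is the whole boundary. Put

$$\hat F=F\prod_{j\in J}r_D(z_j)^{\Delta_j},\qquad \mathcal L_x=\sum_\zeta\Big(\frac{2}{\zeta-x}\,\partial_\zeta-\frac{\Delta_\zeta}{(\zeta-x)^2}\Big).$$

Throughout, $\zeta$ ranges over the points $z_j$ and $\bar z_j$, and $\Delta_\zeta$ is the corresponding $\Delta_j$.

**Definition 2.1.** The family $F$ is *admissible* if it has the following properties.

* **(COV)** $\hat F$ is conformally invariant, and $\hat F^a_D(z_j)=\varphi_j(a)$.
* **(PDE)** $F^{ab}_{\mathbb H,(-\infty,x]}$ is smooth and is annihilated by $\frac\kappa2\partial_x^2+\mathcal L_x$.
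* **(VAC)** There is a function $R(x,y,\boldsymbol z)$, smooth on $\{y\le x\}$, such that
$$\sum_bp(a,b)\,F^{ab}_{\mathbb H,[y,x]}=F^a_{\mathbb H}+(x-y)^2R .$$
* **(ASY)** Consider a sequence of configurations $(D,I,\boldsymbol z)$ and a fixed partition of the indices into clusters $J$. Suppose that hyperbolic distances between different clusters tend to infinity. Suppose that for each $J$, after suitable conformal maps onto the unit disc $\mathbb D$, the points of $J$ converge to distinct points $\boldsymbol z_J'$ and the arc converges to a possibly degenerate arc $I_J$. Then
$$\hat F^{ab}_{D,I}(\boldsymbol z)\longrightarrow\prod_J\hat F^{ab}_{\mathbb D,I_J}(\boldsymbol z'_J).$$

A partition with a single cluster is allowed in (ASY).

We call points *$d$-separated* if their mutual hyperbolic distances are at least $d$. This property persists when the domain shrinks, so collisions of bulk points will never have to be considered. In a product over components, each factor is evaluated at the marked points that the component contains.

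**Lemma 2.2.** *Assume (COV) and (ASY).*

*(a) On $d$-separated configurations, $|\hat F|\le C(d)$.*

*(b) Let a continuous curve $\gamma$ generate the Loewner domains $H_t$. Suppose that the points lie in $H_t$ for $t<\tau\le\infty$ and avoid the closure of $\gamma[0,\tau)$. Suppose that arcs $I_t\subset\partial H_t$ converge as $t\uparrow\tau$, as seen from each point. Then*
$$F^{ab}_{H_t,I_t}\to\prod_{D'}F^{ab}_{D',I'},$$
*where $D'$ ranges over the components of the complement of this closure, and $I'$ is the limiting arc.*

*Proof.* Every sequence of $d$-separated configurations has a subsequence of the type in (ASY). This gives (a).

For (b), the Carathéodory kernel of the $H_t$ with respect to $z_j$ is the component containing $z_j$. By the kernel theorem, the uniformizing maps and conformal radii converge, and points outside the kernel recede to infinite hyperbolic distance. Thus (ASY) applies. ∎

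### 2.2. The exploration process

We use the following known description of nested CLE. For $\kappa>4$ it is the construction of [She], completed by [MS]. For $\kappa<4$ see [She, SW, WW] and, for continuity, [MSW].

The ensemble in $\mathbb H$ can be coupled with a one-sided chordal $\mathrm{SLE}_\kappa(\kappa-6)$ process $\eta$ from $0$ to $\infty$, with Loewner maps $g_t$, as follows.

**(E1)** The curve $\eta$ is continuous. Almost surely it swallows any given nonzero real point without hitting it. Its driving function $W$ and force point $O\le W$ are continuous. The set $\{t:W_t=O_t\}$ has Lebesgue measure zero, and off this set

$$\mathrm dW=\sqrt\kappa\,\mathrm dB_t+\frac{\kappa-6}{W-O}\,\mathrm dt,\qquad \mathrm dO=\frac{2}{O-W}\,\mathrm dt .$$

During each excursion of $W-O$, the curve follows an outermost loop, whose inner side is the arc $I_t=g_t^{-1}[O_t,W_t]$.

**(E2)** Let $\tau$ be a stopping time before which no marked point is swallowed. Seen from each marked point, $I_t$ converges as $t\uparrow\tau$ to an arc $I'$ of the component $D'$ of $\mathbb H\setminus\eta[0,\tau]$ containing that point. Given $\eta[0,\tau]$, the configurations in these components are independent, and there are three cases.

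* If $I'$ is a point, then $D'$ lies outside the explored loops and carries a nested CLE.
* If $I'=\partial D'$, then $D'$ lies inside the loop followed just before $\tau$ and carries a nested CLE.
* Otherwise that loop continues in $D'$ as a chordal $\mathrm{SLE}_\kappa$ between the ends of $I'$, with its inside on the side of $I'$. The remaining components carry independent nested CLEs.

### 2.3. The one-point function

**Lemma 2.3.** *For a field $\varphi$ and boundary height $a$,*
$$\mathsf E\,\varphi(H_\epsilon(z))=\varphi(a)\,u\big(\log(r_D(z)/\epsilon)\big),$$
*where $|u|\le1$ and $e^{\Delta s}u(s)\to c_\theta$ as $s\to\infty$.*

*Proof.* By [SSW], the decrements of the logarithmic conformal radius along the loops around $z$ are independent copies of a variable $Y$ with

$$\mathsf E\,e^{\lambda Y}=\frac{\mathsf n}{2\cos\pi\vartheta(\lambda)},\qquad \vartheta(\lambda)=\sqrt{(1-\nu)^2+2\nu\lambda},\qquad \operatorname{Re}\lambda\le0 .$$

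The formula holds with $u(s)=\mathsf E\,\varrho^{N_s}$, where $\varrho$ is the eigenvalue of $\varphi$ and $N_s$ counts the renewals in $[0,s]$. Summing a geometric series gives, for $\operatorname{Re}\lambda<0$,

$$\int_0^\infty e^{\lambda s}(u(s)-1)\,\mathrm ds=\frac{\mathsf n-2\cos\pi\theta}{\lambda\,\big(2\cos\pi\vartheta(\lambda)-2\cos\pi\theta\big)} .$$

The right side is meromorphic and decays like $\exp(-c|\operatorname{Im}\lambda|^{1/2})$ in vertical strips. Its poles are real. The first two are simple, at $0$ and $\Delta$, with residues $1$ and $-c_\theta$. Invert the transform and move the contour past these two poles. ∎

### 2.4. Separating the points

**Lemma 2.4.** *Let $\kappa<8$ and $0\le\alpha_j<1-\kappa/8$. Let $r_j$ and $r_j'$ be the conformal radii at $d$-separated points before and after a chordal $\mathrm{SLE}_\kappa$ is removed. Then*
$$\mathsf E\prod_j(r_j/r_j')^{\alpha_j}\le C,$$
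*uniformly in the configuration and the endpoints.*

*Proof.* Take the curve $\gamma$ from $0$ to $\infty$ in $\mathbb H$. The distance from $z_j$ to $0$ and to the other points is at least $c(d)\operatorname{Im}z_j$. In this situation, [RZ, Theorem 1.1] gives

$$\mathsf P\big[\operatorname{dist}(z_j,\gamma)\le\delta_j\operatorname{Im}z_j\ \text{ for all }j\in J\big]\le C\prod_{j\in J}\delta_j^{\,1-\kappa/8}$$

for every subset $J$ and all $\delta_j\le1$. Since $r_j'\ge\min(\operatorname{Im}z_j,\operatorname{dist}(z_j,\gamma))$, summation over dyadic $\delta_j$ proves the claim. ∎

Revealing a whole generation of loops at once would not give the moments we need. For example, $\mathsf E\,e^{\Delta Y}=\infty$ for both the Potts spin and the sign field. We therefore explore in short rounds, restarting at well-chosen boundary points.

A *round* is performed in a component that has a single boundary height and at least two marked points. Choose a conformal map onto $\mathbb H$. Run $\eta$ up to the first time $\tau$ at which one of the following happens:

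* a marked point is swallowed;
* the conformal radius at a marked point has been halved;
* a fixed time $T$ is reached.

Then complete the current loop as in (E2) and reveal its height. Afterwards each component containing marked points again has a single boundary height and carries an independent nested CLE. The round *separates* if the points are no longer all in one component.

**Proposition 2.5.** *The maps and $T$ can be chosen so that, after finitely many rounds, the points lie in distinct components whose conformal radii $R_j$ satisfy*
$$\mathsf E\prod_j\big(r_D(z_j)/R_j\big)^{\Delta_j}\le C,$$
*uniformly over $d$-separated configurations.*

*Proof.* Call $\Lambda=\prod_j(r_j/r_j')^{\Delta_j}\ge1$ the cost of a round. Costs multiply, and at most $N-1$ separations are needed. It therefore suffices to bound uniformly the expected cost up to and including the first separating round.

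Choose $q>1$ with $q\Delta_j<1-\kappa/8$ for all $j$. Up to $\tau$ each radius is at most halved. Lemma 2.4 then gives $\mathsf E\Lambda^q\le C_1$, independently of the map and of $T$. By Hölder's inequality, there is $p_0>0$ such that

$$\mathsf E[\Lambda\mathbf 1_E]\le\tfrac12\qquad\text{whenever }\mathsf P[E]\le p_0 . \tag{2.1}$$

By (E1), choose $T$ and $\delta'$ so that, with probability at least $1-p_0$, the curve $\eta[0,T]$ swallows $\pm1$ and stays at distance at least $\delta'$ from both. Choose $\delta\ll\delta'$ so that, on this event, no conformal radius within distance $\delta$ of $\pm1$ is halved by time $T$.

*Far rounds.* Suppose that the points have hyperbolic diameter at least $L$. Place a farthest pair on the imaginary axis. The numbers $\log|z_j|$ then have a gap of length at least $L/N$. Center this gap at zero by scaling, and apply $z\mapsto(z-1)/(z+1)$.

For $L$ large, all points are now within $\delta$ of $\{-1,1\}$, and both neighborhoods are occupied. With this map the round separates with probability at least $1-p_0$. The diameter does not decrease in a nonseparating round. By (2.1), the expected cost until separation is thus at most $C_1\sum_{k\ge0}2^{-k}$, and separation occurs almost surely.

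*Near rounds.* If the diameter is less than $L$, map the first point to $\mathrm i$. The round may be stopped by another point, in which case it separates or halves a radius. Otherwise it lasts until the stopping time defined by the first point alone. At that time, the radius at this point has decreased by a factor with a fixed nontrivial law. So there is $c_2>0$ such that, with probability at least $c_2$, the round separates or multiplies $\prod_jr_j$ by at most $1-c_2$.

By Koebe's theorems, the initial $d$-separation gives $|z_i-z_j|\ge c(d)\,r_D(z_j)$. At the start of a near round we also have $|z_i-z_j|\le C(L)\,r_j$. Hence $r_j\ge c_3\,r_D(z_j)$ at the start of every near round.

It follows that the number of near rounds has bounded expectation, and that the cost accumulated before each of them is bounded by a constant. Each has conditional expected cost at most $C_1$. Summing over the index of the last near round, we find that the expected cost at its end is bounded. Only far rounds follow. ∎

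## 3. The integral functions

In this section $\kappa\in[8/3,4)$, the heights are $\pm$, and $p$ exchanges them. The sign field has $\theta=2-\nu$ and $\Delta=3\kappa/8-1=2h_{2,1}$.

**Lemma 3.1.** *The integral (1.4) does not depend on the contours. It is a single-valued real-analytic function.*

The proof is in Appendix A. Directly from (1.4), the function $\hat{\mathcal I}_\kappa=\mathcal I_\kappa\prod_j(2\operatorname{Im}z_j)^\Delta$ is invariant under real translations and dilations. For $N=1$ it equals $\cos\arg(z-x)$.

### 3.1. Partial differential equations

**Lemma 3.2.** *We have $(\frac\kappa2\partial_x^2+\mathcal L_x)\,\mathcal I_\kappa(x;\boldsymbol z)=0$. Moreover, for each $\zeta_0\in\{z_j,\bar z_j\}$,*

$$\Big[\frac8\kappa\,\partial_{\zeta_0}^2+\sum_{\zeta\ne\zeta_0}\Big(\frac{2}{\zeta-\zeta_0}\partial_\zeta-\frac{\Delta}{(\zeta-\zeta_0)^2}\Big)\Big]\mathcal I_\kappa(\boldsymbol z)=0 . \tag{3.1}$$

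*Proof.* For charges $\rho_i$ at points $u_i$, put
$$f=\prod_{i<k}(u_i-u_k)^{\rho_i\rho_k/2\kappa},\qquad h_i=\frac{\rho_i(\rho_i+4-\kappa)}{4\kappa}.$$
Differentiation gives the usual null-vector identity

$$\Big[\frac{2\kappa}{\rho_0^2}\,\partial_{u_0}^2+\sum_{i\ne0}\Big(\frac2{u_i-u_0}\partial_{u_i}-\frac{2h_i}{(u_i-u_0)^2}\Big)\Big]f=0\qquad\text{if }\rho_0\in\{2,-\kappa/2\}.$$

The integrand of (1.4) has charge $2$ at $x$, charge $-\kappa/2$ at each $\zeta$, and charge $\kappa$ at each $w_r$. The weight at $\zeta$ is $\Delta/2$. The weight at $w_r$ is $1$, so the term of $w_r$ is the total derivative $\partial_{w_r}\big(2f/(w_r-u_0)\big)$.

Apart from the constant $B$, the integral and its derivatives are holomorphic in $\kappa$ for $\operatorname{Re}\kappa<4$, because the contours are disjoint. When $\operatorname{Re}\kappa$ is very negative, we may differentiate under the integral sign and all endpoint terms vanish. Both equations follow by analytic continuation, the second with the charge at $x$ omitted. ∎

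### 3.2. Asymptotics

**Lemma 3.3.** *Consider a sequence of configurations, partitioned into clusters whose mutual hyperbolic distances tend to infinity. Suppose that, after real affine maps depending on $J$, the cluster $J$ converges to distinct points $\boldsymbol z_J'$ of $\mathbb H$, and $x$ converges to $x_J\in[-\infty,\infty]$. Then*
$$\hat{\mathcal I}_\kappa(x;\boldsymbol z)\to\prod_J\hat{\mathcal I}_\kappa(x_J;\boldsymbol z_J').$$

*Proof.* Pass to a subsequence along which, in the coordinate of each cluster $J$, every other cluster converges to a point of $\mathbb R\cup\{\infty\}$. By Lemma 3.1, we may take for $J$ a convergent system of contours that avoids these finitely many points.

Compare two clusters $J$ and $J'$, where the scale $r'$ of $J'$ is the smaller one. The contours of $J'$ lie in a disc of radius $O(r')$. The distance from this disc to the contours of $J$, divided by $r'$, tends to infinity. In particular, the contours are eventually disjoint.

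The factors that couple the two clusters are fixed powers of

$$\frac{(u-w_s)^2}{(u-z_s)(u-\bar z_s)},\qquad s\in J',\quad u\in\{z_r,\bar z_r,w_r\},\quad r\in J .$$

They tend to $1$ uniformly, on the principal branch by our positivity convention. The rest of the integrand is a product over clusters. Each factor has bounded absolute integral in its own coordinate, and its integral converges to the asserted limit. ∎

### 3.3. Möbius covariance

For $x$ near $-\infty$, expand $\mathcal I_\kappa(x;\boldsymbol z)=\sum_{k\ge0}F_k(\boldsymbol z)x^{-k}$, so that $F_0=\mathcal I_\kappa(\boldsymbol z)$.

**Lemma 3.4.** *We have $F_1=0$, and $F_0$ is Möbius covariant. If $\kappa=8/3$, then $F_0\equiv1$.*

*Proof.* We use the rational function from [KP, Section 4.7],
$$G_r=Q(w_r)\prod_{s\ne r}(w_r-w_s)^{-2}.$$
Summing the residues of $Q(u)/\prod_s(u-w_s)^2$ gives $\sum_r\partial_{w_r}G_r=2\sum_r(w_r-\operatorname{Re}z_r)$. As a function of $w_r$, the integrand $f$ of $F_0$ is proportional to $G_r^{-\kappa/4}$. Therefore

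$$\sum_r\partial_{w_r}(G_rf)=2\Big(1-\frac\kappa4\Big)f\sum_r(w_r-\operatorname{Re}z_r).$$

The left side integrates to zero, since $G_rf$ vanishes at the ends of the $r$th contour. The integral of $f\sum_r(w_r-\operatorname{Re}z_r)$ is $-F_1$. Hence $F_1=0$.

Put $\ell_m=\sum_\zeta\big(\zeta^{m+1}\partial_\zeta+\frac\Delta2(m+1)\zeta^m\big)$. Affine covariance gives $\ell_{-1}F_{k+1}=\ell_0F_k=kF_k$. Using this, the coefficients of $x^{-3}$ and $x^{-4}$ in the first equation of Lemma 3.2 read

$$(\kappa-4)F_1=2\ell_1F_0,\qquad(3\kappa-8)F_2=2\ell_1F_1+2\ell_2F_0 .$$

Thus $\ell_1F_0=0$, which completes Möbius covariance.

If $\kappa=8/3$, then also $\ell_2F_0=0$. Taking commutators gives $\ell_mF_0=0$ for all $m\ge-1$. Since $\Delta=0$, the nonvanishing of the Vandermonde determinant shows that $F_0$ is constant. By Lemma 3.3, the constant is $1$. ∎

**Proposition 3.5.** *Set $F^+_{\mathbb H}=\mathcal I_\kappa(\boldsymbol z_J)$ and $F^{+-}_{\mathbb H,(-\infty,x]}=\mathcal I_\kappa(x;\boldsymbol z_J)$. Define $F^-$ and $F^{-+}$ by multiplying these by $(-1)^{|J|}$. Extended by conformal covariance, these functions form an admissible family.*

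*Proof.* The extension is well defined by affine covariance and Lemma 3.4, and (COV) follows. Lemmas 3.2 and 3.3 give (PDE) and (ASY).

For (VAC), apply $\mu(z)=-1/(z-y)$. This gives the convergent series

$$F^{+-}_{\mathbb H,[y,x]}(\boldsymbol z)=\prod_j|\mu'(z_j)|^\Delta\sum_{k\ge0}F_k(\mu(\boldsymbol z))\,(y-x)^k .$$

By Lemma 3.4, its constant term is $F^+_{\mathbb H}(\boldsymbol z)$ and its linear term vanishes. ∎

## 4. The minimal models

We now take the data (1.3). The construction of the correlation functions is the standard one of rational conformal field theory [FRS, Kon]. We recall it in a form from which admissibility can be checked.

### 4.1. Conformal blocks

Let $V$ be the simple Virasoro vertex operator algebra of central charge $1-6/(\mathsf h\mathsf h')$. Its simple modules $L_{r,s}$ have lowest weights $h_{r,s}$, with $1\le r<\mathsf h'$ and $1\le s<\mathsf h$. We use the following known results.

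**(B1)** [Hua, FFK] The $V$-modules form a modular tensor category $\mathcal C$. The object $X=L_{1,2}$ generates a subcategory $\mathcal T$ with simple objects $L_{1,s}$. It is the semisimple Temperley–Lieb category with loop value $\mathsf n$. By the modular $S$-matrix, an $X$-loop around an $L_{r,s}$-strand equals the scalar $2\cos\pi(s\nu-r)$.

**(B2)** [Hua, Mor] Morphisms $M_1\otimes\cdots\otimes M_k\to V$ correspond to conformal blocks on the sphere, with the points in order on the real line. Blocks continue analytically along all paths of distinct points, and exchanges of points act by the braiding. Composition of morphisms corresponds to sewing. On primary vectors, blocks are Möbius covariant and satisfy the BPZ equation of each singular vector.

**(B3)** [Gui] Sewing converges for small sewing parameters, locally uniformly in the positions. Consequently, a block sewn along a tree, with simple modules of lowest weights $h_e$ on the edges, equals $\prod_eq_e^{h_e}$ times a function holomorphic near $q=0$. The value of this function at $q=0$ is the product of the blocks at the vertices, with primary vectors inserted at the nodes.

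### 4.2. Boundary fields and paths

The diagram $\Gamma$ defines a module category over $\mathcal T$ [KO, EO]. Let $A$ be the internal endomorphism algebra of the sum of its simple objects.

Concretely, $\operatorname{Hom}(X^{\otimes k},A)$ has the paths $(a_0\,a_1\cdots a_k)$ in $\Gamma$ as a basis. Multiplication is concatenation, and the duality morphisms of $X$ act by

$$(a)\circ\mathrm{ev}_X=\sum_{b\sim a}\sqrt{S_b/S_a}\;(a\,b\,a),\qquad(a\,b\,c)\circ\mathrm{coev}_X=\delta_{ac}\sqrt{S_b/S_a}\;(a). \tag{4.1}$$

The trace $\operatorname{tr}:A\to V$ with $\operatorname{tr}(a)=S_a$ makes $A$ a symmetric Frobenius algebra. The paths $(a)$ are orthogonal idempotents, and

$$A_{ab}:=(a)A(b)=\bigoplus_{s=1}^{\mathsf h-1}P_s(\Gamma)_{ab}\,L_{1,s}. \tag{4.2}$$

Here $\Gamma$ also denotes the adjacency matrix, and $P_s$ is the polynomial with $P_s(2\cos\alpha)=\sin(s\alpha)/\sin\alpha$.

The algebra $A$ defines the minimal model $(A_{\mathsf h'-1},\Gamma)$, and $(a)$ is its boundary condition $(1,a)$; see [FRS, BPPZ].

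Since $\Gamma$ is bipartite and $h_{1,s+2}>h_{1,s}$, formula (4.2) has the following consequence.

**(LOW)** The unique summand of lowest weight in $A_{aa}$ is $V$. For $a\sim b$, the unique summand of lowest weight in $A_{ab}$ is $X$.

### 4.3. Bulk fields

Let $U=L_{m,m}$. Give $U\otimes U$ the half-braiding in which another strand passes over one copy of $U$ and under the other. A *bulk field* of weights $(h_{m,m},h_{m,m})$ is a morphism $\Phi:U\otimes U\to A$ that is central. This means that left and right multiplication by $\Phi$ agree after the half-braiding.

**Lemma 4.1.** *For each field $\varphi$ with $\theta=m/\mathsf h$, there is a bulk field $\Phi$ with*
$$\operatorname{tr}\big((a)\cdot\Phi\big)=S_a\varphi(a)\,\mathrm{ev}_U\qquad\text{for all }a .$$

*Proof.* The vector $\psi_b=S_b\varphi(b)$ is an eigenvector of $\Gamma$ with eigenvalue $\lambda=2\cos(\pi m/\mathsf h)$. Put $f=\sum_b\psi_b\,(b)\circ\mathrm{ev}_U$.

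Take the copairing $V\to A\otimes A$ of the Frobenius algebra. Bring $U\otimes U$ between its two legs by the half-braiding, apply $f$, and multiply the three factors. Call the result $\Phi_0$. Left multiplication on the first leg of a copairing equals right multiplication on the second. Hence $\Phi_0$ is central.

Because the trace is symmetric, $\operatorname{tr}((a)\cdot\Phi_0)$ is the sum over $b$ of $\psi_b$ times an $A_{ab}$-loop around the arc $\mathrm{ev}_U$. By (B1), an $X$-loop around $U$ equals $\lambda$, so an $L_{1,s}$-loop equals $P_s(\lambda)$. Therefore

$$\operatorname{tr}\big((a)\cdot\Phi_0\big)=\sum_{b,s}P_s(\Gamma)_{ab}\,\psi_b\,P_s(\lambda)\,\mathrm{ev}_U=\psi_a\sum_sP_s(\lambda)^2\,\mathrm{ev}_U .$$

Divide by the positive number $\sum_sP_s(\lambda)^2$. ∎

### 4.4. Correlation functions

Let $\Phi_j$ be the bulk field associated with $\varphi_j$. For $\pi=(a)$ or $\pi=(a\,b\,a)$, let $Z_\pi$ be the conformal block of the morphism

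$$\operatorname{tr}\big(\pi\cdot\Phi_1\cdots\Phi_N\big),$$

evaluated on primary vectors. The two copies of $X$, if present, are placed at $y<x$. The two copies of $U_j$ are placed at $z_j$ and $\bar z_j$. Initially the $z_j$ are close to the real line, in order, to the right of $x$. We normalize phases so that the block of $\mathrm{ev}_{U_j}$ is $(2\operatorname{Im}z_j)^{-\Delta_j}$.

The function $Z_\pi$ is single-valued for $z_j\in\mathbb H$. Indeed, the order of the real parts changes only when a boundary point, or another conjugate pair, passes between some $z_j$ and $\bar z_j$. By (B2), this acts by the half-braiding. By centrality, the outcome is the same product written in the new order. Likewise, symmetry of the trace allows an insertion to pass through $\infty$.

The correlation functions of the minimal model are

$$F^a_{\mathbb H}(\boldsymbol z)=\frac{Z_{(a)}(\boldsymbol z)}{S_a},\qquad F^{ab}_{\mathbb H,[y,x]}(\boldsymbol z)=\frac{Z_{(aba)}(y,x;\boldsymbol z)}{Z_{(aba)}(y,x;\emptyset)}, \tag{4.3}$$

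extended to other domains by conformal covariance.

**Proposition 4.2.** *The family (4.3) is admissible.*

*Proof.* Property (COV) follows from (B2) and Lemma 4.1.

The morphism $\operatorname{tr}(a\,b\,a)$ is a multiple of $\mathrm{ev}_X$. Composing it with $\mathrm{coev}_X$ and using (4.1) gives

$$Z_{(aba)}(y,x;\emptyset)=\mathsf n^{-1}\sqrt{S_aS_b}\;(x-y)^{-2h_{1,2}} . \tag{4.4}$$

Property (PDE) is the level-two BPZ equation at $x$, with $y=\infty$.

*Proof of (VAC).* By (1.3) and (4.4),

$$\sum_bp(a,b)F^{ab}_{\mathbb H,[y,x]}=\frac{(x-y)^{2h_{1,2}}}{S_a}\sum_{b\sim a}\sqrt{S_b/S_a}\;Z_{(aba)} .$$

By the first relation in (4.1), the last sum is the block of a morphism that factors through $\mathrm{ev}_X$. So the fields at $x$ and $y$ fuse only into $V$. By (B3), the right side is analytic at $x=y$, with value $F^a_{\mathbb H}$. It has no term linear in $x-y$, because $V$ has no vector of weight one.

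*Proof of (ASY).* After passing to a subsequence, the Schottky doubles of the marked discs converge to a stable curve. Since the interior points do not collide, this curve is the double of a tree of discs. The discs that contain interior points correspond to the clusters.

Near this curve, $Z_{(aba)}$ is obtained by sewing blocks of the same form on the separate discs, with the copairing of $A$ inserted at each node. To check this, move all bulk points close to the boundaries of their discs. There the statement is associativity together with the defining property of the copairing. It persists under analytic continuation, because all the blocks involved are single-valued.

The bulk fields commute with the idempotents. Hence only $A_{ab}$ contributes at a node that separates $x$ from $y$. At any other node only $A_{aa}$ or $A_{bb}$ contributes, according to the arc to which the subtree is attached.

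By (B3) and (LOW), the leading term has $X$ at the nodes of the first kind and $V$ at the others. All other terms carry an additional positive power of a sewing parameter.

The denominator in (4.3) has the same expansion with the bulk fields omitted. Its leading coefficient is nonzero by (4.4). In the ratio, the powers of the sewing parameters and the constants from the copairing cancel. Vacuum insertions may be erased. What remains is the product, over the discs, of the ratios (4.3), as (ASY) requires. ∎

## 5. The correspondence between loops and fields

### 5.1. Martingales

**Lemma 5.1.** *Let $F$ be admissible, and let $\gamma$ be a chordal $\mathrm{SLE}_\kappa$ from $x$ to $y$. Then*
$$F^{ab}_{D,I}=\mathsf E\prod_{D'}F^{a(D')}_{D'},$$
*where $D'$ ranges over the components of $D\setminus\gamma$, and $a(D')\in\{a,b\}$ is the boundary height of $D'$. This also holds for the family of Section 3 at $\kappa=8/3$.*

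*Proof.* Take $D=\mathbb H$ and $y=\infty$. Let $I_t$ be the part of $\partial H_t$ to the left of the tip. Let $M_t$ be $F^{ab}_{H_t,I_t}$ times the factors $F^{a(D')}_{D'}$ of the components already swallowed.

Between the finitely many swallowing times of marked points, $M$ is a local martingale by (PDE). When a point is swallowed, or as $t\to\infty$ if $\kappa\le4$, the harmonic measure of $I_t$ from that point tends to $1$ or $0$, according to its side [Sch]. By Lemma 2.2(b), $M$ is continuous at the swallowing times and converges to the asserted product.

By Lemma 2.2(a), $\sup_t|M_t|\le C\prod_j(r_j')^{-\Delta_j}$, where the $r_j'$ are the final radii. This is integrable by Lemma 2.4. Hence $M_0=\mathsf EM_\infty$. ∎

**Lemma 5.2.** *Let $F$ be admissible. If $D'$ ranges over the components left after one round in $D$, then*
$$F^a_D=\mathsf E\prod_{D'}F^{a(D')}_{D'} .$$

*Proof.* Take $D=\mathbb H$ and write $\bar F=\sum_bp(a,b)F^{ab}$. For $t<\tau$, put

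$$M_t=\bar F_{H_t,I_t}(\boldsymbol z)=\prod_j|g_t'(z_j)|^{\Delta_j}\;\bar F_{\mathbb H,[O_t,W_t]}(g_t(\boldsymbol z)).$$

Then $M_0=F_{\mathbb H}^a$. Under the Möbius change of coordinates that moves $y$ to a finite point [SWi], property (PDE) becomes

$$\Big[\frac\kappa2\partial_x^2+\frac{\kappa-6}{x-y}\,\partial_x+\frac2{y-x}\,\partial_y+\mathcal L_x\Big]\bar F_{\mathbb H,[y,x]}=0 . \tag{5.1}$$

So $M$ has no drift while $W>O$.

To treat the times when $W=O$, take a smooth function $\chi$ that equals $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. Using (VAC), define $M^\delta$ by replacing $\bar F$ with

$$F^a_{\mathbb H}+\chi\big((x-y)/\delta\big)\,(x-y)^2R .$$

Localize so that all variables stay in a compact set. Where $W-O<\delta/2$, the process $M^\delta$ depends only on the $C^1$ functions $g_t(z_j)$ and $g_t'(z_j)$. Where $W>O$, Itô's formula applies by (E1). Thus $M^\delta$ is a semimartingale, even when $W$ is not.

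The operator in (5.1), applied to the modified function, vanishes for $x-y\ge\delta$. Because of the factor $(x-y)^2$, it is bounded uniformly in $\delta$ elsewhere. The total drift of $M^\delta$ is therefore at most
$$C\int_0^T\mathbf 1\{W_t-O_t\le\delta\}\,\mathrm dt .$$
This tends to zero in $L^1$ by (E1). Also $M^\delta\to M$ uniformly. Hence $M$ is a local martingale.

Before $\tau$, no radius has decreased by more than half, so $M$ is bounded by Lemma 2.2(a). By (E2) and Lemma 2.2(b),

$$F^a_{\mathbb H}=\mathsf E\sum_bp(a,b)\prod_{D'}F^{ab}_{D',I'},$$

where the product is over the components at time $\tau$. The sum over $b$ is the average over the height of the current loop. Apply Lemma 5.1 in each component where this loop is unfinished. ∎

**Proposition 5.3.** *If $F$ is admissible, then the limits (1.2) exist, and*
$$\Big\langle\prod_j\varphi_j(z_j)\Big\rangle^a_D=F^a_D(\boldsymbol z),\qquad\Big\langle\prod_j\varphi_j(z_j)\Big\rangle^{ab}_{D,I}=F^{ab}_{D,I}(\boldsymbol z).$$

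*Proof.* Perform the rounds of Proposition 2.5. In the case of two boundary heights, first draw the chordal SLE. In the end, each $z_j$ lies alone in a component with conformal radius $R_j$ and boundary height $a_j$. By Proposition 2.5 and Lemma 2.4, the variable $\Pi=\prod_jR_j^{-\Delta_j}$ is integrable.

By Lemmas 5.1 and 5.2, the product of $F$ over the current components is a martingale indexed by the rounds. By Lemma 2.2(a), it is dominated by $C\Pi$. With the one-point values in (COV), we obtain

$$F(\boldsymbol z)=\mathsf E\prod_j\varphi_j(a_j)\,R_j^{-\Delta_j}. \tag{5.2}$$

Now condition on the whole exploration, including the revealed heights. The variables $H_\epsilon(z_j)$ become independent. If $R_j\ge\epsilon$, the conditional mean of $\varphi_j(H_\epsilon(z_j))$ is $\varphi_j(a_j)\,u_j(\log(R_j/\epsilon))$, with $u_j$ as in Lemma 2.3. If $R_j<\epsilon$, it is bounded by $\max|\varphi_j|$. In both cases its modulus is at most $C(\epsilon/R_j)^{\Delta_j}$.

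The conditional expectation of the product in (1.2) is therefore dominated by $C\Pi$. By Lemma 2.3, it converges almost surely to the random variable in (5.2). Dominated convergence finishes the proof. ∎

### 5.2. Main theorems

**Theorem 5.4.** *Let $\Gamma$ be an ADE diagram, with $\kappa$ and $p$ as in (1.3). Let $\varphi_1,\dots,\varphi_N$ be fields with exponents $m_1,\dots,m_N$. With one or two boundary heights, the limits (1.2) exist and equal the correlation functions (4.3) of the minimal model $(A_{\mathsf h'-1},\Gamma)$.*

*In particular, $\langle\prod_j\varphi_j(z_j)\rangle^a_{\mathbb H}$ is a conformal block in the $2N$ variables $z_j,\bar z_j$. At each $z_j$ and $\bar z_j$, it satisfies the BPZ equations of orders $m_j^2$ and $(\mathsf h-m_j)(\mathsf h'-m_j)$.*

*Proof.* Combine Propositions 4.2 and 5.3. The stated orders are the levels of the two generating singular vectors that vanish in $L_{m_j,m_j}$. ∎

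**Theorem 5.5.** *(a) For $8/3<\kappa<4$, the correlations of the sign field exist and are given by (SPIN). With boundary height $+$, they satisfy (3.1).*

*(b) For $\mathrm{SLE}_{8/3}$, formula (1.5) holds for every $N$.*

*Proof.* Part (a) follows from Propositions 3.5 and 5.3 and Lemma 3.2.

For (b), Lemma 3.4 gives $F^\pm_D(\boldsymbol z_J)=(\pm1)^{|J|}$. Lemma 5.1 then reads
$$\mathsf E\prod_{j\in J}\sigma_j=\mathcal I_{8/3}(0;\boldsymbol z_J).$$
Expand $\prod_j\frac12(1+e_j\sigma_j)$ and take expectations. ∎

Letting the boundary recede gives monodromy invariant bulk functions of the type discussed in [KP, Section 1.5].

**Corollary 5.6.** *In the setting of Theorem 5.4, the correlation $\langle\prod_j\varphi_j(z_j+\mathrm iR)\rangle^a_{\mathbb H}$ converges as $R\to\infty$. The limit is single-valued on configurations in $\mathbb C$, and it is a finite sum of products of a holomorphic and an antiholomorphic conformal block.*

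*Proof.* Apply (B3) to the node that separates the points $z_j$ from their conjugates. A module of lowest weight $h$ contributes $O(R^{-2h})$, and $h>0$ for every simple module other than $V$. The vacuum term has the stated form. It is single-valued because it is a limit of single-valued functions. ∎

## 6. Conclusions and outlook

The order fields of every unitary minimal model are observables of a conformal loop ensemble, and their correlations solve the bulk BPZ equations. Proposition 5.3 applies to any Markov chain of heights, so other models can be treated by verifying Definition 2.1.

Our statements concern the continuum. We do not prove that a lattice model converges to them. The value $\kappa=4$ is excluded: for the sign field, the pole in Lemma 2.3 becomes double there, and $\Delta$ reaches the threshold of Lemma 2.4. That threshold also excludes primary fields of dimension at least $1-\kappa/8$. Such fields occur in the operator product expansions of the order fields, but a direct construction of them from the loops would need a further argument.

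## Appendix A. Contour manipulations

*Proof of Lemma 3.1.* Each system of contours defines a real-analytic germ. The germ continues along any motion of the points if the contours are dragged along. Every system can be dragged to one consisting of vertical segments: move each $z_j$ down its own contour until it is near $\mathbb R$.

Vertical segments define a function wherever the real parts of the $z_j$ are distinct. A generic motion meets only walls on which exactly two real parts agree. It is therefore enough to show that the continuations from the two sides of such a wall coincide.

Suppose that $\operatorname{Re}z_1=\operatorname{Re}z_2=\xi$ and $\operatorname{Im}z_1>\operatorname{Im}z_2=v$. The contour of $w_1$ passes to the left of the segment $[\bar z_2,z_2]$ in one continuation, and to the right in the other. Write $w_r=\xi+\mathrm is_r$ for $r=1,2$, and fix the other variables. Near the segment, the integrand has the form

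$$G(s_1)\,G(s_2)\,(v^2-s_2^2)^{-\kappa/4}\left(\frac{(s_1-s_2)^2}{s_1^2-v^2}\right)^{\kappa/4},$$

with the same holomorphic function $G$ in both places.

The last factor is single-valued for $s_1\notin[-v,v]$. Its branch with value $1$ at infinity agrees with our positivity convention on both sides. The difference of the two continuations is thus an integral in which $s_1$ encircles $[-v,v]$.

Collapse this loop onto the segment, which is allowed because $\kappa/4<1$. On the upper side, the fraction has argument $-\pi$ for $s_1>s_2$ and $+\pi$ for $s_1<s_2$. On the lower side the arguments are opposite. The difference is therefore a constant multiple of

$$\int_{-v}^v\!\int_{-v}^v\operatorname{sign}(s_1-s_2)\,\frac{G(s_1)G(s_2)\,|s_1-s_2|^{\kappa/2}}{\big((v^2-s_1^2)(v^2-s_2^2)\big)^{\kappa/4}}\,\mathrm ds_1\,\mathrm ds_2 .$$

This vanishes by antisymmetry. ∎

## References

[A+] M. Ang, G. Cai, J. L. Jacobsen, R. Nivesvivat, P. Roux, X. Sun, B. Wu. Exact solution of three-point functions in critical loop models. arXiv:2604.05503.

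[ACSW] M. Ang, G. Cai, X. Sun, B. Wu. Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond. arXiv:2107.01788.

[BB] M. Bauer, D. Bernard. Conformal field theories of stochastic Loewner evolutions. *Comm. Math. Phys.* 239 (2003).

[BPPZ] R. Behrend, P. Pearce, V. Petkova, J.-B. Zuber. Boundary conditions in rational conformal field theories. *Nucl. Phys. B* 579 (2000).

[BPZ] A. Belavin, A. Polyakov, A. Zamolodchikov. Infinite conformal symmetry in two-dimensional quantum field theory. *Nucl. Phys. B* 241 (1984).

[BV] D. Beliaev, F. Johansson Viklund. Some remarks on SLE bubbles and Schramm's two-point formula. *Comm. Math. Phys.* 320 (2013).

[Car] J. Cardy. ADE and SLE. *J. Phys. A* 40 (2007).

[CHI] D. Chelkak, C. Hongler, K. Izyurov. Conformal invariance of spin correlations in the planar Ising model. *Ann. of Math.* 181 (2015).

[CIZ] A. Cappelli, C. Itzykson, J.-B. Zuber. The A-D-E classification of minimal and $A_1^{(1)}$ conformal invariant theories. *Comm. Math. Phys.* 113 (1987).

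[CJSW] G. Cai, S. Jin, X. Sun, B. Wu. Correlation functions of 2D critical models via a KPZ relation for conformal blocks. arXiv:2611.32485.

[DJNS] M. Downing, J. L. Jacobsen, R. Nivesvivat, H. Saleur. Two-point functions in boundary loop models. arXiv:2602.12000.

[Dub] J. Dubédat. Double dimers, conformal loop ensembles and isomonodromic deformations. *J. Eur. Math. Soc.* 21 (2019).

[EO] P. Etingof, V. Ostrik. Module categories over representations of $SL_q(2)$ and graphs. *Math. Res. Lett.* 11 (2004).

[FFK] G. Felder, J. Fröhlich, G. Keller. Braid matrices and structure constants for minimal conformal models. *Comm. Math. Phys.* 124 (1989).

[FLPW] Y. Feng, M. Liu, E. Peltola, H. Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.

[FRS] J. Fuchs, I. Runkel, C. Schweigert. TFT construction of RCFT correlators I, IV. *Nucl. Phys. B* 646 (2002), 715 (2005).

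[GC] A. Gamsa, J. Cardy. Correlation functions of twist operators applied to single self-avoiding loops. *J. Phys. A* 39 (2006).

[Gui] B. Gui. Convergence of sewing conformal blocks. *Commun. Contemp. Math.* 26 (2024).

[Hua] Y.-Z. Huang. Virasoro vertex operator algebras, the (nonmeromorphic) operator product expansion and the tensor product theory. *J. Algebra* 182 (1996). Rigidity and modularity of vertex tensor categories. *Commun. Contemp. Math.* 10 (2008).

[KO] A. Kirillov, V. Ostrik. On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories. *Adv. Math.* 171 (2002).

[Kon] L. Kong. Open-closed field algebras. *Comm. Math. Phys.* 280 (2008).

[KP] K. Kytölä, E. Peltola. Conformally covariant boundary correlation functions with a quantum group. *J. Eur. Math. Soc.* 22 (2020). arXiv:1408.1384.

[Mor] Y. Moriwaki. Vertex operator algebra and parenthesized braid operad. arXiv:2209.10443.

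[MS] J. Miller, S. Sheffield. Imaginary geometry I. *Probab. Theory Related Fields* 164 (2016). Imaginary geometry III. *Ann. of Math.* 184 (2016).

[MSW] J. Miller, S. Sheffield, W. Werner. CLE percolations. *Forum Math. Pi* 5 (2017).

[Pas] V. Pasquier. Two-dimensional critical systems labelled by Dynkin diagrams. *Nucl. Phys. B* 285 (1987).

[RZ] M. Rezaei, D. Zhan. Higher moments of the natural parameterization for SLE curves. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017).

[SC] J. Simmons, J. Cardy. Twist operator correlation functions in $O(n)$ loop models. *J. Phys. A* 42 (2009).

[Sch] O. Schramm. A percolation formula. *Electron. Comm. Probab.* 6 (2001).

[She] S. Sheffield. Exploration trees and conformal loop ensembles. *Duke Math. J.* 147 (2009).

[SSW] O. Schramm, S. Sheffield, D. Wilson. Conformal radii for conformal loop ensembles. *Comm. Math. Phys.* 288 (2009).

[SW] S. Sheffield, W. Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. *Ann. of Math.* 176 (2012).

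[SWi] O. Schramm, D. Wilson. SLE coordinate changes. *New York J. Math.* 11 (2005).

[WNS] S. O. Warnaar, B. Nienhuis, K. Seaton. New construction of solvable lattice models including an Ising model in a field. *Phys. Rev. Lett.* 69 (1992).

[WW] W. Werner, H. Wu. On conformally invariant CLE explorations. *Comm. Math. Phys.* 320 (2013).
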